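\documentclass{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\fO}{\mathfrak O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\Lalg}{L^{\mathrm{alg}}}

\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\theoremstyle{definition}
\newtheorem{rem}[Th]{Remark}
\newtheorem{Defi}[Th]{Definition}

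\begin{document}
\title[Non-vanishing mod $p$ for ring class characters]{Non-vanishing modulo $p$ of Rankin--Selberg $L$-values for ring class characters of prime conductor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime, $K$ an imaginary quadratic field, and $f$ a newform of weight two that is not Eisenstein modulo $p$.
In the definite case, we show that for a set of primes $q$ of density one, the algebraic part of $L(f/K,\chi,1)$ is a $p$-adic unit for at least $q^{1/2-\epsilon}$ ring class characters $\chi$ of conductor $q$.
Under the generalized Riemann hypothesis, the bound becomes $q^{1-\epsilon}$, and this exponent is best possible.
In the indefinite case, we prove the same bounds for the $p$-indivisibility of Heegner points on elliptic curves.
\end{abstract}

\maketitle

\section{Introduction}
Let $p$ be an odd prime.
Given a family of $L$-values with $p$-integral algebraic parts, one would like to know how many of them are prime to $p$.
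The question is best understood for twists by characters whose conductor is a power of a fixed prime $q\ne p$.
For Dirichlet $L$-values, it was answered by L.~Washington in \cite{Was78}.
W.~Sinnott gave a second proof in \cite{Sin87}.
He summed over Galois conjugates to turn the vanishing of an $L$-value modulo $p$ into a linear relation of bounded length among translates of one function, and he excluded such relations by an independence theorem.

For anticyclotomic twists of a modular form over an imaginary quadratic field, V.~Vatsal obtained the required independence from Ratner's theorems; see \cite{Vat02,Vat03}.
C.~Cornut treated Heegner points in \cite{Cor02}, and M.~Chida and M.-L.~Hsieh treated forms of higher weight in \cite{CH18}.
For cyclotomic twists of a form of weight two, the cases $q=2,3$ were settled recently by W.~He and X.~Yan in \cite{HY26}.

Less is known when the conductor runs over large primes.
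A.~Burungale and H.-S.~Sun showed in \cite{BS20} that $\gg M^{1/2-\epsilon}$ Dirichlet $L$-values of modulus $M$ are non-zero modulo $p$, provided that $p\nmid M\varphi(M)$.
For Dirichlet twists of a modular form, J.~Lee and Sun found $\gg M$ characters among all moduli up to $M$ with a comparable property; see \cite[Theorem~D]{LS}.
For twists by class group characters, P.~Michel and A.~Venkatesh proved in \cite{MV07} that the number of non-zero central values is at least a power of the discriminant (see also \cite{BT20}).
Their count rests on an archimedean upper bound for each value, and does not carry over to characteristic $p$.

We prove an analogue of the bound of Burungale and Sun in the setting of Vatsal and Cornut, for ring class characters of prime conductor.
Fix embeddings of $\overline\QQ$ into $\CC$ and $\overline\QQ_p$.
The algebraic part $\Lalg(f/K,\chi)$ of $L(f/K,\chi,1)$ is taken with respect to Gross's period, as recalled in Section~\ref{S:A}.

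\begin{lthm}\label{thmA}
Let $f$ be a newform of weight two on $\Gamma_0(N)$, and let $K$ be an imaginary quadratic field whose discriminant is prime to $N$.
Suppose that the part of $N$ supported on primes inert in $K$ is a square-free product of an odd number of primes.
Let $p$ be an odd prime such that $a_\ell(f)-\ell-1$ is a $p$-adic unit for some prime $\ell\nmid N$.
Let $\epsilon>0$.
Then for all primes $q$ outside a set of density zero, at least $q^{1/2-\epsilon}$ ring class characters $\chi$ of conductor $q$ satisfy
\[
\ord_p\left(\Lalg(f/K,\chi)\right)=0.
\]
Under the generalized Riemann hypothesis (GRH) for Dedekind zeta functions, there are at least $q^{1-\epsilon}$ such characters.
\end{lthm}

Write $K[q]$ for the ring class field of conductor $q$.
When the sign of the functional equation is $-1$, we have:

\begin{lthm}\label{thmB}
Let $E/\QQ$ be an elliptic curve of conductor $N$ that is an optimal quotient of $J_0(N)$, and let $K$ be an imaginary quadratic field in which every prime factor of $N$ splits.
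Let $p$ be an odd prime such that $E[p]$ is irreducible.
Let $y_q\in E(K[q])$ be a Heegner point of conductor $q$, and let $\epsilon>0$.
Then for all primes $q$ outside a set of density zero, at least $q^{1/2-\epsilon}$ characters $\chi:\Gal(K[q]/K)\to\overline\FF_p^\times$ satisfy
\[
\sum_{\sigma}y_q^\sigma\otimes\chi(\sigma)\ne0\quad\text{in }E(K[q])\otimes\overline\FF_p.
\]
Under GRH, there are at least $q^{1-\epsilon}$ such characters.
\end{lthm}

\begin{rem}
There are only $O(q)$ ring class characters of conductor $q$, so the exponent obtained under GRH cannot be improved.
GRH is used only to bound from below the multiplicative order of $p$ modulo most primes.
The prime $p$ may divide $N$, the discriminant of $K$, or the degree $[K[q]:K]$.
\end{rem}

\subsection*{Outline of proofs}
Both theorems come from one statement about an arbitrary non-constant function on the class set of a definite quaternion order.
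Its proof has four steps.
\begin{itemize}
\item[(1)] Show that a Gross point of conductor $q$ and its translate by an ideal class of large height are rarely close to a given Hecke correspondence.
\item[(2)] Deduce that any bounded number of such translates are jointly equidistributed.
\item[(3)] Deduce that some character with non-zero period modulo $p$ has order divisible by \emph{all} the large prime factors of $[K[q]:K]$. Otherwise, the translates would satisfy a linear relation of bounded length.
\item[(4)] Show that, for almost all $q$, such a character has many conjugates under the Frobenius at $p$.
\end{itemize}
Step (1) is Proposition~\ref{prop:count}.
It relies on a sieve estimate proved in the appendix.
Step (2) is Theorem~\ref{thm:indep}, where we use the classification of joinings by M.~Einsiedler and E.~Lindenstrauss \cite{EL19}.
Steps (3) and (4) are carried out in Section~\ref{S:periods}.
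Step (3) adapts the argument of Sinnott and Vatsal to prime conductors.
Galois conjugation of characters of prime conductor was used in characteristic zero by G.~Chinta \cite{Chi02}.

\begin{rem}
The joint equidistribution in step (2) is of the kind predicted by the mixing conjecture of Michel and Venkatesh \cite{MV06}.
The strategy of combining \cite{EL19} with a sieve bound for the mass near Hecke correspondences is due to I.~Khayutin \cite{Kha19}, who treated orders of bounded conductor in varying fields.
See also \cite{ALMW22,BBK,BM23}.
Here the field is fixed and the conductor grows, and we prove the case we need in full.
\end{rem}

\begin{rem}
Equidistribution of small Galois orbits, as in \cite{Mic04}, applies to a subgroup whose \emph{index} is a small power of the discriminant.
Step (3) requires subgroups whose \emph{order} is an arbitrarily small power of $q$, and it requires several of them at once.
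\end{rem}

\noindent Our results leave the following questions open.
\begin{itemize}
\item One expects a positive proportion of the $L$-values to be units for every large $q$.
We obtain neither a positive proportion nor a power bound for every $q$.
\item We do not obtain a power bound for class group characters of varying fields.
Step (4) would then need information on the prime factors of class numbers.
\end{itemize}

\section{Notation and Gross points}\label{S:notation}
Let $K$ be an imaginary quadratic field with discriminant $D$, class number $h_K$ and quadratic character $\eta$.
The letters $\ell$, $q$ and $r$ denote primes.
We write $\widehat M=M\otimes\widehat\ZZ$ and $M_\ell=M\otimes\ZZ_\ell$.
A superscript $1$ indicates the elements of norm, or reduced norm, one.

The ring class group of conductor $q$ is
\[
C_q=K^\times\backslash\widehat K^\times/(\widehat\ZZ+q\widehat\cO_K)^\times\simeq\Gal(K[q]/K).
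\]
It is also the group of fractional ideals prime to $q$, modulo the principal ideals with a generator congruent to a rational integer modulo $q$.
Its order is $2h_K(q-\eta(q))/|\cO_K^\times|$, and complex conjugation acts on it by inversion.

\begin{Defi}
The \emph{height} $\|\sigma\|$ of $\sigma\in C_q$ is the least norm of an integral ideal of $\cO_K$, prime to $q$, in the class $\sigma$.
\end{Defi}

The number of classes of height at most $Y$ is $O(Y)$, uniformly in $q$.

\begin{Lemma}\label{lem:torsion}
If $\sigma\in C_q$ has odd order $n>1$, then $\|\sigma\|\ge q^{1/n}$.
\end{Lemma}

\begin{proof}
Let $\fa$ be an integral ideal in the class $\sigma$.
Then $\fa^n=(\alpha)$ with $\alpha\in\ZZ+q\cO_K$.
If $\alpha\in\ZZ$, then $\fa=\overline\fa$ and so $\sigma=\sigma^{-1}$, which is impossible.
Hence $|\alpha|^2\ge q^2|D|/4\ge q$.
\end{proof}

Let $B$ be a definite quaternion algebra over $\QQ$ containing $K$, and let $R\subset B$ be an Eichler order containing $\cO_K$.
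Its class set
\[
\Cl(R)=B^\times\backslash\widehat B^\times/\widehat R^\times
\]
is finite.
Write $B=K\oplus Kj$, where $j\alpha=\overline\alpha j$ for $\alpha\in K$ and $j^2=-\nu$ for a positive integer $\nu$.
Thus $\nrd(\alpha+\beta j)=|\alpha|^2+\nu|\beta|^2$.
Implied constants may depend on these data.

We always take $q$ so large that $q\nmid 2D$, $R_q\simeq M_2(\ZZ_q)$ and $j\in R_q^\times$.
Put
\[
\fO=\cO_K\otimes\ZZ_q,\qquad \fO'=\ZZ_q+q\fO .
\]
Every element of $\fO'\setminus q\fO$ is a unit of $\fO'$.
We identify $R_q$ with $\End_{\ZZ_q}(\fO)$ in such a way that $\cO_K$ acts by multiplication.
Then $j$ acts by $x\mapsto j_0\overline x$ for some $j_0\in\fO^\times$.
Define $g_q\in R_q$ by $g_q(1)=1$ and $g_q(\sqrt D)=q\sqrt D$, so that $g_q\fO=\fO'$ and $\nrd(g_q)=q$.
The \emph{Gross points} of conductor $q$ give the well-defined classes
\[
x_q(\sigma)=[\sigma g_q]\in\Cl(R),\qquad\sigma\in C_q.
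\]
For a function $\phi$ on $\Cl(R)$ and a character $\chi$ of $C_q$ with values in the same field, the \emph{toric period} is
\[
P_\phi(\chi)=\sum_{\sigma\in C_q}\chi(\sigma)\,\phi(x_q(\sigma)).
\]

\section{Measures attached to Gross points}\label{S:measures}
In this section, we lift the Gross points to a homogeneous space and carry out step (1).

Fix a set $S=\{\ell_1,\ell_2\}$ of two primes that split in $K$ and at which $R$ is maximal.
For $\ell\in S$, identify $R_\ell$ with $M_2(\ZZ_\ell)$ so that $K_\ell$ is the diagonal subalgebra.
Then $K_\ell j$ consists of the antidiagonal matrices.
Put $\QQ_S=\QQ_{\ell_1}\times\QQ_{\ell_2}$ and $K_S=K\otimes\QQ_S$, and let
\[
G=\SL_2(\QQ_S),\qquad \Gamma=R[1/\ell_1\ell_2]^1,\qquad X=\Gamma\backslash G.
\]
The space $X$ is compact.
Let $m$ be its invariant probability measure.
Let $A\simeq\ZZ^2$ be the subgroup of $G$ generated by $\diag(\ell_1,\ell_1^{-1})$ in the first factor and $\diag(\ell_2,\ell_2^{-1})$ in the second.
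By Mautner's lemma, an $A$-invariant function in $L^2(X)$ is invariant under the upper and lower unipotent subgroups of both factors.
Hence $A$ acts ergodically on $(X,m)$.

Let $\cB$ be the group of $b\in\widehat B^\times$ with $\nrd(b)\in\QQ_{>0}$, and let $W=\prod_{\ell\notin S}R_\ell^1$.
The norm theorem and strong approximation give
\[
X=B^\times\backslash\cB/W.
\]
Since $\nrd(\widehat R^\times)=\widehat\ZZ^\times$, the natural map $X\to\Cl(R)$ is surjective.
Its fibres are open and closed.

For $q\notin S$, we choose $g\in\cB$ as follows.
Its component at $q$ is $g_q$.
At $\ell\ne q$, its component is an element of $R_\ell^\times$ of reduced norm $q$, which is diagonal if $\ell\in S$.
Let $T$ be the compact group $K^1\backslash\widehat K^1$, with its Haar probability measure.
We use the same letter for an element of $T$ and its image in $C_q$.
For $\tau\in T$, the point $[\tau g]\in X$ lies above $x_q(\tau)$.
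Since $A\subset\widehat K^1$ commutes with $g$, we have
\begin{equation}\label{eq:invariance}
[\tau g]\,a=[\tau a g]\qquad(a\in A).
\end{equation}

\begin{Lemma}\label{lem:marginal}
As $q\to\infty$, the distribution of $[\tau g]$ for $\tau\in T$ converges weakly to $m$.
\end{Lemma}

\begin{proof}
Let $U\subset\widehat R^\times$ be a principal congruence subgroup whose level is a power of $\ell_1\ell_2$.
Let $F\ge0$ be a function on the finite set $B^\times\backslash\widehat B^\times/U$.
As $U$ and $F$ vary, the restrictions to $X$ give all non-negative locally constant functions on $X$.

As $h$ runs over $\fO^1$, the lattice $h\fO'$ is uniformly distributed over $(q-\eta(q))/2$ of the sublattices of index $q$ in $\fO$.
Therefore
\[
\int_{\fO^1}F(\tau hg)\,dh\le\frac2{q-1}\,(T_qF)(\tau gg_q^{-1}),
\]
where $T_q$ is the Hecke operator.
Write $F=F_0+F_1$, where $F_0$ factors through the reduced norm and $F_1$ is orthogonal to all such functions.
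The value of $T_qF_0$ at $\tau gg_q^{-1}$ is $(q+1)\int_XF\,dm$.
By the Jacquet--Langlands correspondence and the Ramanujan bound in weight two, $T_qF_1=O_F(\sqrt q)$.
Averaging over $\tau$, we see that every weak limit of our distributions is at most $2m$.
Such a limit is an $A$-invariant probability measure by \eqref{eq:invariance}, so it equals $m$ by ergodicity.
\end{proof}

For $i\ge1$, let $U_i$ be the subgroup of $\SL_2(\ZZ_{\ell_1})\times\SL_2(\ZZ_{\ell_2})$ whose first component is diagonal modulo $\ell_1^i$.

\begin{Defi}
Let $\delta\in B^\times$ and $z\in K_S^\times$ satisfy $\nrd(\delta)\nrd(z)=1$ in $\QQ_S$.
We define the open set
\[
\cD_i(\delta,z)=\{(\Gamma y,\Gamma\delta yzu):y\in G,\ u\in U_i\}\subset X^2.
\]
\end{Defi}

\begin{Prop}\label{prop:count}
Fix $\delta$ and $z$ as above, and let $0<\kappa\le1$.
Suppose that $q$ is sufficiently large and that $\sigma\in T$ satisfies $\|\sigma\|\ge q^\kappa$.
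Then for all $i\ge1$, the set of $\tau\in T$ such that
\[
([\tau g],[\tau\sigma g])\in\cD_i(\delta,z)
\]
has measure $O(1/i+1/q)$.
The implied constant is independent of $i$, $q$ and $\sigma$.
\end{Prop}

\begin{proof}
Fix a finite set $\mathcal T$ of representatives for $K^1\backslash\widehat K^1/\widehat\cO_K^1$, and represent $\tau$ and $\sigma$ in $\mathcal T\widehat\cO_K^1$.
For large $q$, the component $h=\sigma_q$ lies in $\fO^1$, and $\tau_q$ is uniformly distributed in $\fO^1$.
Consider the lattice
\[
\Lambda=\{\alpha\in\cO_K:\sqrt D\,\alpha\in h\fO'\}.
\]
It has index $q$ in $\cO_K$ and contains $q\cO_K$.

\emph{The lattice $\Lambda$ has no short vector.}
Let $\alpha\in\Lambda\setminus q\cO_K$.
Then $\sqrt D\,\alpha\in h\fO'^\times$, so $\alpha$ is a unit at $q$.
Moreover, the class of $\sigma$ in $C_q$ is that of the ideal $\mathfrak t\cdot(\sqrt D\,\alpha)^{-1}$, where $\mathfrak t$ is the ideal of an element of $\mathcal T$.
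This is also the class of $\mathfrak t\cdot(\sqrt D\,\overline\alpha)$.
Clearing the bounded denominator of $\mathfrak t$ gives $\|\sigma\|\ll|\alpha|^2$.
Non-zero elements of $q\cO_K$ have norm at least $q^2$, so
\begin{equation}\label{eq:short}
|\alpha|\gg q^{\kappa/2}\quad\text{for all }\alpha\in\Lambda\setminus\{0\}.
\end{equation}

\emph{Reduction to a Diophantine equation.}
Suppose that $\tau$ lies in the set under consideration.
Write $\delta=\delta_S\delta^S$ for the decomposition of $\delta\in\widehat B^\times$ into its parts at $S$ and away from $S$.
There are $\gamma_1,\gamma_2\in B^\times$, $w_1,w_2\in W$, $y\in G$ and $u\in U_i$ such that
\[
\tau g=\gamma_1yw_1,\qquad\tau\sigma g=\gamma_2\delta_Syzuw_2.
\]
Both $\gamma_1$ and $\gamma_2$ have reduced norm $q$.
Thus $\gamma=\gamma_2\delta\gamma_1^{-1}$ has reduced norm $\nrd(\delta)$, and
\begin{equation}\label{eq:gamma}
\gamma=\tau\sigma\,gvg^{-1}\,\tau^{-1},\qquad\text{where }v=(zu)^{-1}w_2^{-1}\delta^Sw_1.
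\end{equation}
Away from $q$, the right-hand side lies in a fixed compact set.
At $\ell_1$, each of its factors is diagonal except $u^{-1}$, which is diagonal modulo $\ell_1^i$.
Hence there is a positive integer $e$, independent of $i$, $q$, $\sigma$ and $\tau$, such that
\[
eq\gamma=\alpha+\ell_1^i\beta j
\]
with $\alpha,\beta\in K$ integral away from $q$.
We may assume that $c=e^2\nrd(\delta)$ is an integer.

For large $q$ we have $v_q\in R_q^\times$, so \eqref{eq:gamma} gives $\gamma\tau_q\fO'=h\tau_q\fO'$.
Put $b=\ell_1^i\beta j_0\tau_q^{-2}$.
Then $\alpha x+b\overline x\in qh\fO'$ for all $x\in\fO'$.
Taking $x=1$ and $x=q\sqrt D$, we obtain
\begin{equation}\label{eq:local}
\alpha+b\in qh\fO',\qquad\sqrt D\,(\alpha-b)\in h\fO'.
\end{equation}
These conditions show that $\alpha$ and $\beta$ are integral at $q$.
Since $q\fO\subset h\fO'$, they also show that $\alpha\in\Lambda$.
Taking reduced norms, we arrive at
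\begin{equation}\label{eq:quadric}
|\alpha|^2+\nu\ell_1^{2i}|\beta|^2=cq^2,\qquad\alpha\in\Lambda,\quad\beta\in\cO_K.
\end{equation}

\emph{Each solution accounts for a set of measure at most $4/(q-1)$.}
Fix a solution of \eqref{eq:quadric}.
The group $\fO^1$ has $q-\eta(q)$ classes modulo $q$.
We claim that the first condition in \eqref{eq:local} confines $\tau_q$ to at most four of them.
If $\alpha\notin q\cO_K$, then $\alpha$ is a unit at $q$, and the congruence $b\equiv-\alpha$ determines $\tau_q^2$ modulo $q$.
If $\alpha=q\alpha_1$ with $\alpha_1\in\cO_K$, then the condition forces $\beta=q\beta_1$ with $\beta_1\in\cO_K$.
Both $\alpha_1$ and $\beta_1$ have norm at most $c$, and
\[
\alpha_1+\ell_1^i\beta_1j_0\tau_q^{-2}\in h\fO'.
\]
If $\beta_1=0$, then $\sqrt D\,\alpha_1$ is a non-zero vector of $\Lambda$ of bounded length, contrary to \eqref{eq:short}.
So $\beta_1$ is a unit at $q$, and $\tau_q^{-2}$ lies on a given affine line in $\fO/q\fO$.
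A line meets the smooth conic $x\overline x=1$ in at most two points, which proves the claim.

\emph{Counting the solutions.}
There are $O(1)$ solutions of \eqref{eq:quadric} with $\beta=0$.
To count the others, define a multiplicative function $F$ by
\[
F(\ell)=1+\eta(\ell)\ \text{ if }\ell\nmid\nu\ell_1,\qquad F(\ell_1^k)=(k+1)^2,\qquad F(\ell^k)=k+1\ \text{ in all other cases.}
\]
For $n\ge1$, the number of $\beta\in\cO_K$ with $\nu\ell_1^{2i}|\beta|^2=n$ is at most $6F(n)/(2i+1)$.
Let $w(n)$ be the number of $\alpha\in\Lambda$ with $cq^2-|\alpha|^2=n$.
It remains to prove that
\begin{equation}\label{eq:sum}
\sum_{n\ge1}w(n)F(n)\ll q.
\end{equation}

Let $\varrho(d)$ be the proportion of $\alpha\in\cO_K/d\cO_K$ with $|\alpha|^2\equiv c\pmod d$.
This function is multiplicative.
For $\ell\nmid2cD$ we have $\varrho(\ell^k)=(\ell-\eta(\ell))/\ell^{k+1}$.
For the remaining primes, Hensel's lemma gives $\varrho(\ell^k)\ll\ell^{-k}$, because $c\ne0$.
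If $q\nmid d$, replacing $c$ by $cq^2$ does not change $\varrho(d)$.

By \eqref{eq:short} and Minkowski's second theorem, $\Lambda$ has a fundamental domain of diameter $O(q^{1-\kappa/2})$.
Let $Z=2\pi cq/\sqrt{|D|}$, which is the area of the disc $|\alpha|^2<cq^2$ divided by the covolume of $\Lambda$.
For $d\le q^{\kappa/2}$, each class modulo $d\cO_K$ meets $\Lambda$ in a coset of $d\Lambda$.
This coset has $Zd^{-2}(1+O(dq^{-\kappa/2}))$ points in the disc.
Hence
\[
\sum_{n\ge1,\ d\mid n}w(n)=\varrho(d)Z+O(Zdq^{-\kappa/2}).
\]
For large $q$, Lemma~\ref{lem:sieve} therefore applies with $y=q^{\kappa/20}$ and $\lambda=60/\kappa$.
It gives \eqref{eq:sum}.
\end{proof}

\section{Independence results}\label{S:indep}
We now show that translates of Gross points by classes of large height are independent.
A \emph{joining} is a probability measure on $X^n$ that is invariant under the diagonal action of $A$ and projects to $m$ on each factor.
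We use the following special case of \cite[Theorem~1.4]{EL19}.
Its hypotheses hold because $\SL_1(B)$ is almost simple over $\QQ$, the group $G$ is generated by unipotent elements, and $A$ is a discrete diagonal subgroup of rank two whose eigenvalues at each $\ell\in S$ are powers of $\ell$.

\begin{Th}[Einsiedler--Lindenstrauss]\label{thm:EL}
Let $n\ge2$ and let $\mu$ be an $A$-ergodic joining on $X^n$.
Then there are an algebraic subgroup $\mathbf H\subset\SL_1(B)^n$ defined over $\QQ$, a subgroup $H$ of finite index in $\mathbf H(\QQ_S)$ and an element $y\in G^n$, such that $\mu$ is the Haar measure on the closed orbit $\Gamma^nHy$.
\end{Th}

Let $\cD\subset X^2$ be the set of all points $(\Gamma y,\Gamma\delta yz)$ with $y\in G$, $\delta\in B^\times$, $z\in K_S^\times$ and $\nrd(\delta)\nrd(z)=1$.

\begin{Lemma}\label{lem:joining}
Let $\mu$ be a joining on $X^n$ whose projection to each pair of factors gives measure zero to $\cD$.
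Then $\mu=m^{\otimes n}$.
\end{Lemma}

\begin{proof}
Since $A$ is ergodic on $X$, almost every ergodic component of $\mu$ is a joining with the same property.
So we may assume that $\mu$ is as in Theorem~\ref{thm:EL}.
Let $B^0$ be the simple Lie algebra of elements of trace zero in $B$, and let $\fh\subset(B^0)^n$ be the Lie algebra of $\mathbf H$.
It maps onto each factor, since otherwise a projection of $\mu$ would be carried by an $m$-null set.
If $\fh$ maps onto each pair of factors, then $\fh=(B^0)^n$ by Goursat's lemma.
In this case $H=G^n$, because $G$ has no proper subgroup of finite index, and we are done.

Otherwise, after renumbering, the image of $\fh$ in the first two factors is the graph of an automorphism of $B^0$.
This automorphism is conjugation by some $\delta\in B^\times$.
A pair $(u_1,u_2)\in G^2$ that normalizes the graph satisfies
\begin{equation}\label{eq:graph}
u_2=\zeta\,\delta u_1\delta^{-1}\quad\text{for some }\zeta\text{ in the centre of }G.
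\end{equation}
In particular, this holds for the first two coordinates of each element of $H$.

Take $a\in A$ with both components non-trivial, and put $a'=y(a,\dots,a)y^{-1}$.
The support of $\mu$ is $A$-invariant, so $Ha'\subset\Gamma^nH$.
Thus $a'^{-1}Ha'$ is covered by countably many cosets of $H$.
By Baire's theorem, an open subgroup of $a'^{-1}Ha'$ lies in $H$, and so $a'$ normalizes $\fh\otimes\QQ_S$.
Hence \eqref{eq:graph} applies to $a'$ as well.
It shows that $z=y_1^{-1}\delta^{-1}y_2$ commutes with $a^2$, so that $z\in K_S^\times$.
For $(u_1,\dots,u_n)\in H$, we now have
\[
(\Gamma u_1y_1,\Gamma u_2y_2)=(\Gamma u_1y_1,\Gamma\delta\,u_1y_1\,z\zeta)\in\cD.
\]
This contradicts the hypothesis on $\mu$.
\end{proof}

\begin{Th}\label{thm:indep}
Let $n\ge2$ and $0<\kappa\le1$.
The following holds for every sufficiently large prime $q$.
If $\sigma_1,\dots,\sigma_n$ are squares in $C_q$ and $\|\sigma_s\sigma_t^{-1}\|\ge q^\kappa$ whenever $s\ne t$, then the map
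\[
C_q\longrightarrow\Cl(R)^n,\qquad\tau\longmapsto\bigl(x_q(\tau\sigma_1),\dots,x_q(\tau\sigma_n)\bigr)
\]
is surjective.
\end{Th}

\begin{proof}
Suppose that there are counterexamples for infinitely many $q$.
Every square $\rho^2=\rho/\overline\rho$ in $C_q$ comes from $T$, so we may lift each $\sigma_s$ to $T$.
Let $\mu_q$ be the distribution of $([\tau\sigma_sg])_s\in X^n$ for $\tau\in T$.
After passing to a subsequence, $\mu_q$ converges weakly to a measure $\mu$.
It is a joining by \eqref{eq:invariance} and Lemma~\ref{lem:marginal}.

Let $\mu'$ be the projection of $\mu$ to a pair of factors.
Since $\cD_i(\delta,z)$ is open, Proposition~\ref{prop:count} gives $\mu'(\cD_i(\delta,z))\ll1/i$.
Thus $\bigcap_i\cD_i(\delta,z)$ is $\mu'$-null.
For a given $\delta$, the possible $z$ form a coset of $K_S^1$, and $K_S^1$ is the product of $A$ with a group contained in every $U_i$.
So countably many of these null sets cover $\cD$.
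Lemma~\ref{lem:joining} now gives $\mu=m^{\otimes n}$.

The finitely many fibres of $X^n\to\Cl(R)^n$ are open and non-empty.
Hence each has positive $\mu_q$-measure for large $q$ in our subsequence, which is a contradiction.
\end{proof}

\section{A theorem on toric periods modulo \texorpdfstring{$p$}{p}}\label{S:periods}
In this section, $p$ is an odd prime, $\FF\subset\overline\FF_p$ is a finite field, and $\phi:\Cl(R)\to\FF$ is a non-constant function.
Characters take values in $\overline\FF_p^\times$.

\begin{Th}\label{thm:order}
Let $\epsilon>0$ and $a\ge1$.
The following holds for every sufficiently large prime $q$ with $p^a\nmid q-\eta(q)$.
If $k\ge1$ and $r_1,\dots,r_k>q^\epsilon$ are distinct prime factors of $q-\eta(q)$, then there is a character $\chi$ of $C_q$, of order divisible by $r_1\cdots r_k$, such that $P_\phi(\chi)\ne0$.
\end{Th}

\begin{proof}
Let $\Sigma$ be the Sylow $p$-subgroup of $C_q$.
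We have $|\Sigma|\le h_Kp^a$ and $k\le2/\epsilon$.
For large $q$, each $r_t$ is odd, and $C_q$ has a subgroup $H_t$ of order $r_t$.

Choose $h_t\in H_t$ uniformly and independently.
For $s\in\Sigma$ and a non-zero vector $(e_t)\in\{0,\pm1\}^k$, the element $s\prod_th_t^{e_t}$ is uniformly distributed on a set of more than $q^\epsilon$ classes.
So its height is less than $q^{\epsilon/2}$ with probability $O(q^{-\epsilon/2})$.
There are boundedly many such elements, and we fix $h_1,\dots,h_k$ so that all of them have height at least $q^{\epsilon/2}$.
By Lemma~\ref{lem:torsion}, every $s\ne1$ in $\Sigma$ has height at least $q^{1/|\Sigma|}$.

For $\omega\in\{0,1\}^k$, write $h^\omega=\prod_th_t^{\omega_t}$ and $|\omega|=\sum_t\omega_t$.
The $2^k|\Sigma|$ classes $sh^\omega$ have odd order, so they are squares.
By the previous paragraph, Theorem~\ref{thm:indep} applies to them, with $\kappa$ independent of $q$.
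Consider
\[
\Phi(\tau)=\sum_{\omega\in\{0,1\}^k}(-1)^{|\omega|}\sum_{s\in\Sigma}\phi\bigl(x_q(\tau sh^\omega)\bigr).
\]
The points in this sum can be prescribed freely by the choice of $\tau$.
As $\phi$ is not constant, we can change one term and keep all the others.
Hence $\Phi(\tau)\ne0$ for some $\tau$.

Fourier inversion on $C_q/\Sigma$, a group of order prime to $p$, gives
\[
\Phi(\tau)=\frac1{[C_q:\Sigma]}\sum_\chi\chi(\tau)^{-1}P_\phi(\chi)\prod_{t=1}^k\bigl(1-\chi(h_t)^{-1}\bigr).
\]
So some $\chi$ satisfies $P_\phi(\chi)\ne0$ and $\chi(h_t)\ne1$ for every $t$.
Its order is divisible by every $r_t$.
\end{proof}

For $n$ prime to $p$, write $o_p(n)$ for the order of $p$ in $(\ZZ/n\ZZ)^\times$.

\begin{Defi}
A number $\theta\in(0,1)$ is \emph{admissible} if $o_p(r)\ge r^\theta$ for all primes $r$ outside a set of density zero.
\end{Defi}

\begin{rem}\label{rk:admissible}
The integer $\prod_{k\le Y}(p^k-1)$ has $O(Y^2)$ prime factors, so every $\theta<1/2$ is admissible.
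Under GRH, every $\theta<1$ is admissible, by a theorem of P.~Erd\H os and M.~R.~Murty \cite{EM99}.
\end{rem}

The next lemma is close to results of P.~Kurlberg and C.~Pomerance in \cite{KP05}.

\begin{Lemma}\label{lem:orders}
Let $\theta$ be admissible, let $0<\theta'<\theta$, and let $0<\epsilon<1/4$.
Write $n_\epsilon(q)$ for the product of the primes $r>q^\epsilon$ dividing $q-\eta(q)$.
Then the primes $q$ with $o_p(n_\epsilon(q))<q^{\theta'}$ have upper density $O(\epsilon)$, where the implied constant depends only on $\theta-\theta'$.
\end{Lemma}

\begin{proof}
Put $\xi=(\theta-\theta')/3$.
Let $x$ be large, let $x<q\le2x$, and write $n=q-\eta(q)=q\pm1$.
We discard $q$ in each of the following cases.
\begin{itemize}
\item[(a)] \emph{The square of a prime $r>x^\epsilon$ divides $n$.}
This happens for $O(x^{1-\epsilon})$ integers $n$.
\item[(b)] \emph{The part $n'$ of $n$ supported on primes $\ell\le(2x)^\epsilon$ exceeds $x^\xi$.}
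Apply the Brun--Titchmarsh inequality to the powers of these $\ell$ up to $\sqrt x$, and the trivial bound to larger powers.
This gives $\sum_q\log n'\ll\epsilon x$.
So we lose $O(\epsilon x/(\xi\log x))$ primes.
\item[(c)] \emph{We have $n=tr$ for a prime $r>x^{1-\epsilon}$.}
For each $t\le3x^\epsilon$, Brun's sieve allows $O(x/(\varphi(t)\log^2x))$ primes $q$.
The total is $O(\epsilon x/\log x)$.
\item[(d)] \emph{A prime $r\in(x^\epsilon,x^{1-\epsilon}]$ with $o_p(r)<r^\theta$ divides $n$.}
The sum of $1/r$ over such primes tends to zero, because $\theta$ is admissible.
By the Brun--Titchmarsh inequality, we lose $o(x/\log x)$ primes.
\item[(e)] \emph{Two distinct prime factors $r,r'$ of $n$ satisfy $\gcd(r-1,r'-1)>x^{\xi\epsilon^2}$.}
A given value $d$ of the greatest common divisor occurs for $O(xd^{-2}\log^2x)$ integers $n$.
The total is $O(x^{1-\xi\epsilon^2}\log^2x)$.
\end{itemize}
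For the remaining $q$, write $n_\epsilon(q)=r_1\cdots r_k$.
By (a) and (b), this product is $\gg x^{1-\xi}$.
There are at most $\epsilon^{-2}$ pairs of its prime factors.
Using (c), (d) and (e), we find that
\[
o_p(n_\epsilon(q))\ge\frac{\prod_to_p(r_t)}{\prod_{s<t}\gcd(r_s-1,r_t-1)}\gg x^{\theta(1-\xi)-\xi}\ge x^{\theta'+\xi}.
\]
So $o_p(n_\epsilon(q))\ge q^{\theta'}$ when $x$ is large.
\end{proof}

\begin{Th}\label{thm:main}
Let $\theta$ be admissible and let $0<\theta_0<\theta$.
For all primes $q$ outside a set of density zero, at least $q^{\theta_0}$ characters $\chi$ of $C_q$ satisfy $P_\phi(\chi)\ne0$ and do not factor through the class group of $K$.
\end{Th}

\begin{proof}
Fix $\theta'$ with $\theta_0<\theta'<\theta$, and choose $0<\epsilon<1/4$ and $a\ge1$.
By Lemma~\ref{lem:orders}, outside a set of primes of upper density $O(\epsilon+p^{-a})$, we have $p^a\nmid q-\eta(q)$ and $o_p(n_\epsilon(q))\ge q^{\theta'}$.
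For such $q$, if it is large, Theorem~\ref{thm:order} gives a character $\chi$ of order divisible by $n_\epsilon(q)$ with $P_\phi(\chi)\ne0$.
Since $\phi$ takes values in $\FF$, we have
\[
P_\phi\bigl(\chi^{|\FF|}\bigr)=P_\phi(\chi)^{|\FF|}.
\]
So every conjugate of $\chi$ over $\FF$ has non-zero period.
The number of conjugates is at least $o_p(n_\epsilon(q))/[\FF:\FF_p]$, which exceeds $q^{\theta_0}$ for large $q$.
Their order exceeds $h_K$, so they do not factor through the class group.

The primes for which the conclusion fails thus have upper density $O(\epsilon+p^{-a})$.
Now let $\epsilon\to0$ and $a\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{thmA}}\label{S:A}
Write $N=N^+N^-$, where the prime factors of $N^+$ split in $K$ and those of $N^-$ are inert.
Let $B$ be the definite quaternion algebra of discriminant $N^-$.
It contains $K$, and it has an Eichler order $R$ of level $N^+$ containing $\cO_K$.
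The Jacquet--Langlands correspondence attaches to $f$ a Hecke eigenfunction $\phi$ on $\Cl(R)$, unique up to scalars.
We scale $\phi$ so that its values lie in the totally real Hecke field of $f$, are integral in $\overline\QQ_p$, and include a unit.

We use the formula of B.~Gross \cite{Gro87} and S.~Zhang \cite{Zha01}, in the form given in \cite[Theorem~1.2]{CST14}.
It provides a period $\Omega$, depending only on $f$, $K$ and $\phi$, such that
\begin{equation}\label{eq:gross}
\Lalg(f/K,\chi):=\frac{q\,L(f/K,\chi,1)}{\Omega}=P_\phi(\chi)P_\phi(\chi^{-1})
\end{equation}
for every ring class character $\chi$ of prime conductor $q\nmid ND$.

The two factors in \eqref{eq:gross} have the same valuation.
Indeed, $j\fO'=j_0\fO'$.
For $\ell\ne q$, the orders $jR_\ell j^{-1}$ and $R_\ell$ are Eichler orders of the same level containing $\cO_K$, so they are conjugate under $K_\ell^\times$.
Hence $jg_q=\sigma_0g_qw$ for some $\sigma_0\in\widehat K^\times$ and some $w$ normalizing $\widehat R$.
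By multiplicity one, $w$ acts on $\phi$ by a sign.
As $\phi$ is left invariant under $j$, we get $\phi(x_q(\sigma))=\pm\phi(x_q(\sigma^{-1}\sigma_0))$, and therefore
\[
P_\phi(\chi)=\pm\chi(\sigma_0)P_\phi(\chi^{-1}).
\]

Let $\overline\phi$ be the reduction of $\phi$, which takes values in a finite subfield of $\overline\FF_p$.
It is non-zero.
If it were constant, then $a_\ell(f)$ would reduce to $\ell+1$ for all $\ell\nmid N$, contrary to our hypothesis.
So Theorem~\ref{thm:main} applies to $\overline\phi$.
The Teichm\"uller lift $\chi$ of each character that it provides has conductor $q$, and $P_\phi(\chi)$ is a $p$-adic unit.
By \eqref{eq:gross}, so is $\Lalg(f/K,\chi)$.
Remark~\ref{rk:admissible} gives the two exponents in Theorem~\ref{thmA}. \qed

\section{Proof of Theorem~\ref{thmB}}\label{S:B}
We reduce the Heegner points at a supersingular prime, following Cornut \cite{Cor02} and Vatsal \cite{Vat03}.
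By the Chebotarev density theorem, there is a prime $v\nmid2NDp$ whose Frobenius in $\Gal(K(E[p])/\QQ)$ is a complex conjugation.
Then $v$ is inert in $K$, and $E(\FF_{v^2})/pE(\FF_{v^2})\ne0$.
Fix a place of $\overline\QQ$ above $v$.

A Heegner point on $X_0(N)$ depends on an ideal $\mathfrak N$ with $\cO_K/\mathfrak N\simeq\ZZ/N\ZZ$.
There are finitely many such ideals, so we may fix one.
We need the following two known facts.
\begin{itemize}
\item[(a)] A Heegner point of conductor one reduces to a supersingular point.
The endomorphism ring of this point is an Eichler order $R\supset\cO_K$ of level $N$ in the definite quaternion algebra of discriminant $v$.
The supersingular points of $X_0(N)$ are defined over $\FF_{v^2}$ and are in bijection with $\Cl(R)$.
For large $q$, the Heegner points of conductor $q$ form one orbit under $C_q$.
For a suitable base point, and with the Artin map suitably normalized, the conjugate by $\sigma$ reduces to $x_q(\sigma)$.
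See \cite[\S3]{Cor02}.
\item[(b)] The quotient of $J_0(N)(\FF_{v^2})$ by the classes of degree zero divisors supported on supersingular points is killed by $T_\ell-\ell-1$ for all $\ell\nmid Nv$.
This combines a theorem of Y.~Ihara \cite{Iha75}, which describes the quotient in terms of the Shimura subgroup, with the fact that this subgroup is Eisenstein \cite{Rib88}.
See also \cite[\S4]{Cor02}.
\end{itemize}

Since $E$ is an optimal quotient and $v$ is odd, the map $J_0(N)\to E$ has connected kernel modulo $v$.
By Lang's theorem, it is surjective on $\FF_{v^2}$-points.
As $E[p]$ is irreducible, some $\ell\nmid Nv$ satisfies $a_\ell(E)\not\equiv\ell+1\pmod p$.
It follows from (b) that the differences of supersingular points generate $E(\FF_{v^2})/pE(\FF_{v^2})$.
Choose a non-zero homomorphism $\psi:E(\FF_{v^2})\to\FF_p$.
Then the composite
\[
\phi:\Cl(R)\longrightarrow X_0(N)(\FF_{v^2})\longrightarrow E(\FF_{v^2})\xrightarrow{\ \psi\ }\FF_p
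\]
is not constant.

The ideal $v\cO_K$ splits completely in $K[q]$.
So reduction followed by $\psi$ defines a linear map $E(K[q])\otimes\overline\FF_p\to\overline\FF_p$.
By (a), it sends $\sum_\sigma y_q^\sigma\otimes\chi(\sigma)$ to a root of unity times $P_\phi(\chi)$.
Theorem~\ref{thm:main} and Remark~\ref{rk:admissible} complete the proof. \qed

\appendix
\section{A sieve estimate}
We prove the bound used in Proposition~\ref{prop:count}.
The method is that of Erd\H os \cite{Erd52}, D.~Wolke \cite{Wol71} and P.~Shiu \cite{Shi80}.
Fix non-negative multiplicative functions $\varrho$ and $F$ such that
\[
\varrho(\ell)=\ell^{-1}+O(\ell^{-2}),\qquad\varrho(\ell^k)\ll\ell^{-k},\qquad F(\ell^k)\le(k+1)^2,
\]
and such that $F(\ell)=1+\eta(\ell)$ for all but finitely many $\ell$.

\begin{Lemma}\label{lem:sieve}
Let $\lambda\ge1$, $y\ge2$ and $Z>0$.
Let $w$ be a non-negative function on the integers $1\le n\le y^\lambda$ such that
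\[
\Bigl|\sum_{d\mid n}w(n)-\varrho(d)Z\Bigr|\le Zy^{-6}\qquad\text{for all }d\le y^3.
\]
Then $\sum_nw(n)F(n)\ll Z$, where the implied constant depends only on $\lambda$, $\varrho$ and $F$.
\end{Lemma}

\begin{proof}
We may assume that $y$ is large.
For $a\le y$ and $2\le z\le\sqrt y$, let $W(a,z)$ be the total weight of the multiples of $a$ that have no prime factor $\ell\le z$ with $\ell\nmid a$.
Selberg's upper bound sieve of level $y^2$ (see \cite[Chapter~6]{IK04}) gives
\begin{equation}\label{eq:selberg}
W(a,z)\ll\frac{Z\varrho(a)}{\log z}\cdot\frac a{\varphi(a)}+Zy^{-3}.
\end{equation}
Put $H(a)=F(a)\varrho(a)a/\varphi(a)$, $L=4\lambda+2$ and $z_0=e^{4L}$.
Let $z\ge z_0$ and $\delta=L/\log z$, so that $\delta\le1/4$.
For $\ell\le z$ we have $\ell^\delta\le1+e^L\delta\log\ell$.
Summing over the integers $a$ with no prime factor above $z$, we obtain
\begin{equation}\label{eq:rankin}
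\sum_aH(a)a^\delta\ll\exp\Bigl(\sum_{\ell\le z}\frac{1+\eta(\ell)}{\ell^{1-\delta}}\Bigr)\ll\log z.
\end{equation}

Put $\xi=1/(2z_0)$.
Call $n$ \emph{exceptional} if it is divisible by some $\ell^k>y^\xi$ with $k\ge2$ and $\ell\le\sqrt y$.
The least such power of $\ell$ is at most $y$, so the exceptional integers have total weight $O(Zy^{-\xi/2})$.
The divisor bound gives $F(n)\ll y^{\xi/4}$ for $n\le y^\lambda$.
Hence the exceptional integers contribute $O(Z)$.

For any other $n$, list the prime powers exactly dividing $n$ in increasing order of the primes.
Let $a$ be the longest initial product that is at most $y$, and write $n=ab$.
If $b>1$, let $\ell$ be its least prime factor.
Note that $F(b)\le4^t$ if $b$ has $t$ prime factors, counted with multiplicity.

Suppose first that $b=1$ or $\ell>\sqrt y$.
Then $F(b)\le4^{2\lambda}$.
By \eqref{eq:selberg}, and by \eqref{eq:rankin} with $z=y$, these integers contribute
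\[
\ll\sum_{a\le y}F(a)W(a,\sqrt y)\ll Z.
\]

Suppose next that $\ell\le\sqrt y$.
Since $n$ is not exceptional, the power of $\ell$ exactly dividing $n$ is at most $\sqrt y$.
Hence $a>\sqrt y$.
If $\ell\le z_0$, then $a$ would be a product of at most $z_0$ prime powers, each at most $y^\xi$, and this would give $a\le\sqrt y$.
So $\ell>z_0$.
Let $s\ge2$ be the integer with $y^{1/(s+1)}<\ell\le y^{1/s}$.
Then $s\le(\log y)/(4L)$ and $F(b)\le4^{\lambda(s+1)}$, and $a$ has no prime factor above $y^{1/s}$.
By \eqref{eq:rankin} with $z=y^{1/s}$, the sum of $H(a)$ over such $a>\sqrt y$ is $O(e^{-Ls/2}\log y)$.
Applying \eqref{eq:selberg} with $z=y^{1/(s+1)}$, we find that these integers contribute
\[
\ll Z\sum_{2\le s\le(\log y)/(4L)}4^{\lambda(s+1)}\Bigl((s+1)e^{-Ls/2}+y^{-1}\Bigr)\ll Z.\qedhere
\]
\end{proof}

\end{document}
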